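\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Question}[Theorem]{Question}
\newtheorem*{KeyLemma}{Key Lemma}
\newtheorem*{BoundaryKeyLemma}{Key Lemma at infinity}
\numberwithin{equation}{section}

\title[Entropy and scalar curvature]{Entropy of Brownian motion on 3-manifolds with a lower scalar curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
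We prove that Brownian motion on the universal cover of a closed aspherical $3$-manifold with scalar curvature at least $-6$ has entropy at most $4$, with equality only for hyperbolic metrics.
The analogous bound for the volume entropy was conjectured by Agol, Storm and Thurston and is known to be false.
Our estimate recovers Perelman's volume inequality for hyperbolic $3$-manifolds without Ricci flow, and shows that this inequality is stable at a linear rate with a universal constant.
In dimensions four and higher no such entropy bound holds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main results}
This paper determines to what extent a lower bound on the scalar curvature $R$ of a closed aspherical manifold limits the exponential growth of its universal cover, when growth is measured by the heat kernel.
Informally, the answer is the following; Theorems \ref{Thm:entropy} and \ref{Thm:higher} below give the exact statements.

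\begin{quote}
\textit{On the universal cover of a closed aspherical $3$-manifold with $R \geq -6$, the volume occupied by diffusing heat grows at most at the exponential rate found in $\IH^3$. \\
From dimension $4$ on, the scalar curvature gives no control over this rate.}
\end{quote}

Let $(M,g)$ be a closed, connected Riemannian manifold, $\td M$ its universal cover and $p_t(x,y)$ the heat kernel of $\partial_t - \Delta$ on $\td M$.
The \emph{entropy} of Brownian motion, introduced by Kaimanovich \cite{Kai}, and its \emph{linear drift} are
\begin{align*}
\beta &= \lim_{t \to \infty} -\frac1t \int_{\td M} p_t(x,y) \log p_t(x,y)\, dy, \\
\ell &= \lim_{t \to \infty} \frac1t \int_{\td M} \dist(x,y)\, p_t(x,y)\, dy.
\end{align*}
Both limits exist and do not depend on $x$.
They are related to the bottom $\lambda_0$ of the spectrum of $\td M$ and to the volume entropy $h$, the exponential growth rate of balls in $\td M$, by
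\begin{equation} \label{eq:chain}
4 \lambda_0 \leq \beta \leq h^2 \qquad \text{and} \qquad \ell^2 \leq \beta
\end{equation}
(see \cite{Kai}, \cite{Led90}, \cite{Led10}).
In $\IH^n$ all of these quantities equal $(n-1)^2$.
If $\Ric \geq -(n-1)$, then $h \leq n-1$ by volume comparison, so they are all bounded by their hyperbolic values.

Under the weaker assumption $R \geq -n(n-1)$, the two ends of the first chain in (\ref{eq:chain}) behave differently.
The bound $4\lambda_0 \leq (n-1)^2$ survives under suitable topological assumptions.
This was shown by Davaux \cite{Dav} and Wang--Zhu \cite{WZ} with the Dirac operator, and by Munteanu--Wang \cite{MW} in dimension $3$ with the Green's function.
For the volume entropy, Agol, Storm and Thurston \cite{AST} conjectured that $R \geq -6$ implies $h \leq 2$ in dimension $3$.
By the theorem of Besson, Courtois and Gallot \cite{BCG}, this would have implied Schoen's conjecture in that dimension: a metric with $R \geq -6$ on a closed hyperbolic $3$-manifold has at least the hyperbolic volume.
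Schoen's conjecture in dimension $3$ does follow from Perelman's work (\cite{Per}, see also \cite{AST}).
The entropy conjecture, however, was disproved by Kazaras, Song and Xu \cite{KSX} on every closed hyperbolic $3$-manifold.

This leaves open whether the conjecture holds for the intermediate invariant $\beta$.
We have not seen this version posed in print, and to our knowledge no upper bound on $\beta$ in terms of the scalar curvature was known in any dimension $n \geq 3$.
We write $R_- = \max \{ -R, 0 \}$.

\begin{Theorem} \label{Thm:entropy}
Let $(M,g)$ be a closed aspherical Riemannian $3$-manifold. Then
\begin{equation} \label{eq:integralbound}
\beta^{3/2} \vol(M,g) \leq \int_M \big( \tfrac23 R_- \big)^{3/2}.
\end{equation}
If $R \geq -6$, then $\beta \leq 4$, and equality holds if and only if $g$ has constant sectional curvature $-1$.
\end{Theorem}

Asphericity cannot be dropped.
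A metric of positive scalar curvature on $(S^1 \times S^2) \# (S^1 \times S^2)$ has $\beta \geq 4\lambda_0 > 0$, and rescaling makes $\beta$ as large as we like.

By (\ref{eq:chain}), the theorem contains the bound $\lambda_0 \leq 1$.
It has two further immediate consequences.

\begin{Corollary} \label{Cor:drift}
Let $M$ be a closed aspherical $3$-manifold.
If $g$ has $R \geq -6$, then $\ell \leq 2$, with equality if and only if $g$ is hyperbolic.
Every Ricci flow $(g_t)_{t \in [0,T)}$ on $M$ satisfies $\beta(g_t) \leq t^{-1}$.
\end{Corollary}

The estimate behind Theorem \ref{Thm:entropy} can take the place of the false conjecture in the argument of Besson, Courtois and Gallot.
Since it comes with explicit error terms, it yields the following.
Here $\SO(3)$ stands for the orientation preserving linear isometries between the relevant tangent spaces.

\begin{Theorem} \label{Thm:stability}
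There is a universal constant $C < \infty$ with the following property.
Let $(M,g_0)$ be a closed oriented hyperbolic $3$-manifold, let $g$ be a metric on $M$ with $R \geq -6$, and put $\mathcal{D} = \vol(M,g) - \vol(M,g_0)$.
Then there is a smooth map $\Phi : (M,g) \to (M,g_0)$, homotopic to the identity, such that
\begin{equation} \label{eq:stability}
\int_M \min \big\{ 1, \dist ( d\Phi, \SO(3) )^2 \big\} \, d\!\vol_g \leq C \mathcal{D}.
\end{equation}
Moreover, for each $\delta \in (0,\frac12)$ there is a set of $g$-volume at most $C \delta^{-2} \mathcal{D}$ outside of which $\Phi$ is injective and the singular values of $d\Phi$ lie in $[1-\delta, 1+\delta]$.
\end{Theorem}

The inequality $\mathcal{D} \geq 0$ is Perelman's, and only its proof here is new.
Qualitative stability theorems, obtained by compactness, also exist in this area (see \cite{Song} for the volume entropy).
What Theorem \ref{Thm:stability} adds is the linear rate, with a constant that does not depend on $M$ and without any further assumption on $g$.

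Our last result shows that Theorem \ref{Thm:entropy} is special to low dimensions.
It applies in particular to hyperbolic manifolds, on which the bound for $\lambda_0$ does hold.

\begin{Theorem} \label{Thm:higher}
Let $M$ be a closed orientable manifold of dimension $n \geq 4$ whose fundamental group contains a free group of rank $2$.
Then $M$ carries metrics with $R > -1$ and arbitrarily large entropy $\beta$.
\end{Theorem}

On a closed surface of negative Euler characteristic, conformal invariance gives $\beta = -2\pi\chi / \text{area}$, which is at most $1$ if $R \geq -2$.
So the implication $R \geq -n(n-1) \Rightarrow \beta \leq (n-1)^2$ holds for closed aspherical $n$-manifolds exactly when $n \leq 3$.

Two questions remain that we cannot answer.

\begin{Question}
Does the bound $h \leq 2$ hold for closed $3$-manifolds with $R \geq -6$ and non-positive sectional curvature?
\end{Question}

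\begin{Question}
Our proof bounds the logarithmic gradients of the Martin kernels by $2$ in the $L^3$-mean.
For which $q > 3$ does the same bound hold in the $L^q$-mean?
\end{Question}

\subsection{Outline of the proofs} \label{subsec:outline}
The strategy resembles that of Bamler's work on the long-time behavior of Ricci flow \cite{Bam}, although none of his theorems is used.
There, a lower scalar curvature bound is converted into an area bound by the Gauss--Bonnet theorem.
An earlier form of that argument needed incompressible surfaces, which an aspherical manifold may lack.
Two ideas carry the general case.
Estimates that are unavailable on $M$ are applied on $\td M$, and the incompressible surfaces are replaced by two-dimensional objects that always exist.
In \cite{Bam} these objects are minimal simplicial complexes.

We make two analogous changes to an estimate of Stern \cite{Ste}.
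He controls the scalar curvature through the Gauss--Bonnet theorem on the level sets of a harmonic map $M \to S^1$.
This requires $b_1(M) > 0$, and it does not see the growth of $\td M$.
We replace these level sets by those of the Green's function $G$ of $\td M$, and then send the pole to infinity.

For a positive harmonic function $k$ put $f = |\nabla \log k|$ and
\begin{equation} \label{eq:defQ}
Q(k) = f \big( \tfrac32 f^2 + R + |\mathring A|^2 \big).
\end{equation}
Here $\mathring A$ is the traceless second fundamental form of the level sets of $k$, and $Q(k) = 0$ at points where $f = 0$.
Note that $Q$ vanishes on the Poisson kernels of $\IH^3$, for which $f = 2$.
Write $u = -\log G$.
In the next two statements $M$ is a closed aspherical $3$-manifold.

\begin{KeyLemma}
Assume that $\td M$ has a positive Green's function, and let $\varphi \in C^\infty_c((0,1))$ be non-negative.
Then there is a constant $C$ such that for every pole $y \in \td M$ and every $L \geq 1$ the function $G = G(\cdot,y)$ satisfies
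\[ \int_{\td M} \varphi(u/L)\, Q(G)\, G \leq C + \frac{C}{L} \int_{\{ 0 \leq u \leq L \}} G. \]
\end{KeyLemma}

The calculation behind this lemma is due to Stern and to Munteanu--Wang \cite{MW} (see also \cite{AMO}).
Its point is that each level set is connected, so that all Euler characteristics together contribute only a bounded amount.

The new step is to integrate over the pole and exchange the roles of the two variables.
The weight $G$ then becomes the occupation measure of Brownian motion, and the integral becomes one along Brownian paths over a time of order $L$.
Along such a path the normalized Green's function converges to a Martin kernel $k_\xi$, distributed according to the harmonic measure $\nu_x$.
Dividing by $L$, we arrive at an inequality on $M$ with no error term.

\begin{BoundaryKeyLemma}
If $\beta > 0$, then
\[ \int_M \int Q(k_\xi)(x) \, d\nu_x(\xi)\, dx \leq 0. \]
\end{BoundaryKeyLemma}

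By a formula of Kaimanovich, $\beta$ is the mean of $f^2$ with respect to the same measure, and Theorem \ref{Thm:entropy} follows.
The lemma even controls the mean of $f^3$.
Since this exponent equals the dimension, it bounds the total Jacobian of the barycenter map of \cite{BCG} formed with the harmonic measures.
This leads to Theorem \ref{Thm:stability}.

In dimensions $n \geq 4$ a graph has codimension at least $3$.
The boundary of its neighborhood then carries positive scalar curvature, and we can shrink it and insert a long cylinder over it.
This proves Theorem \ref{Thm:higher}.

\subsection{Structure of the paper}
Section \ref{sec:BM} collects the facts on Brownian motion that we need and estimates occupation times.
Section \ref{sec:key} proves both Key Lemmas.
Theorems \ref{Thm:entropy} and \ref{Thm:stability} and Corollary \ref{Cor:drift} are deduced in Section \ref{sec:main}.
Section \ref{sec:higher} proves Theorem \ref{Thm:higher} and can be read on its own.

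\section{Brownian motion on the universal cover} \label{sec:BM}
\subsection{Background}
Let $\Gamma = \pi_1(M)$, and fix a bounded fundamental domain $D \subset \td M$ and a point $o \in D$.
We denote by $X_t$ the Brownian motion on $\td M$ with generator $\Delta$, and by $\IP_x, \IE_x$ its law and expectation when $X_0 = x$.
In Sections \ref{sec:BM} and \ref{sec:key}, constants may depend on $(M,g)$.

The entropy vanishes if and only if all bounded harmonic functions on $\td M$ are constant \cite{Kai}.
So if $\beta > 0$, then $\td M$ is transient, and the Green's function $G(x,y) = \int_0^\infty p_t(x,y)\,dt$ is finite for $x \neq y$.
We assume transience from now on.
The function $G$ is symmetric and $\Gamma$-invariant, and for $\theta \geq 0$
\begin{equation} \label{eq:occupation}
\int_{\td M} G(x,y) \theta(y)\, dy = \IE_x \int_0^\infty \theta(X_t)\, dt.
\end{equation}

Since $\td M$ has bounded geometry, the elliptic and parabolic Harnack inequalities hold uniformly.
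In particular, $\sup_{x,y} p_t(x,y) \leq C p_{t+1}(o,o)$ for $t \geq 1$.
The right side is integrable in $t$, so $G(x,y) \to 0$ as $\dist(x,y) \to \infty$.
The set $\{ G \leq 1 \}$ has positive distance from the diagonal, and interior estimates give
\begin{equation} \label{eq:interior}
|\nabla_x G| + |\nabla^2_x G| \leq C G \qquad \text{on} \quad \{ G \leq 1 \}.
\end{equation}
The regular level sets of $G(\cdot,y)$ are compact, and the divergence theorem gives
\begin{equation} \label{eq:flux}
\int_{\{ G(\cdot,y) = s \}} |\nabla G| = 1.
\end{equation}

We use two theorems on the Martin boundary.
The first is the convergence theorem of Doob and Hunt (see \cite{Anc}).
For $\IP_x$-almost every path, the functions $G(\cdot,X_t)/G(o,X_t)$ converge locally uniformly, and hence smoothly, to a positive harmonic function $k_\xi$.
The law $\nu_x$ of the boundary point $\xi$ depends equivariantly on $x$ and satisfies $d\nu_x = k_\xi(x)\, d\nu_o$.
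The second is Kaimanovich's formula \cite{Kai}:
\begin{equation} \label{eq:kaimanovich}
\beta \vol(M) = \int_D \int |\nabla \log k_\xi|^2(x) \, d\nu_x(\xi)\, dx.
\end{equation}

Finally, let $\Theta$ be a function on $\td M \times \td M$ that is invariant under the diagonal action of $\Gamma$.
Decomposing $\td M$ into translates of $D$ shows that
\begin{equation} \label{eq:swap}
\int_D \int_{\td M} \Theta(x,y)\, dx\, dy = \int_D \int_{\td M} \Theta(x,y)\, dy\, dx,
\end{equation}
provided that the negative part of $\Theta$ has finite integral.

\subsection{Occupation times}
Put $u(x,y) = -\log G(x,y)$ and $u^+ = \max \{u, 0\}$.
For a path starting at $x$ let
\[ T_L = \big| \{ t \geq 0 \; : \; u(x,X_t) \leq L \} \big|. \]
The limit $\gamma$ in the next lemma is known as the Green speed; compare \cite{BHM} for random walks.

\begin{Lemma} \label{Lem:occupation}
Assume that $\beta > 0$.
Then there is a $\gamma \in (0,\infty)$ such that $u(x,X_t)/t \to \gamma$ holds $\IP_x$-almost surely for every $x$.
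Moreover,
\[ \sup_{x \in \td M,\; L \geq 1} \IE_x \big[ (T_L/L)^2 \big] < \infty. \]
\end{Lemma}

\begin{proof}
\emph{Step 1: the limit exists.}
By the Harnack inequality, $G(\cdot,z) \geq c \min \{ G(y,z), 1 \}$ on $B(y,1)$.
The function $G(\cdot,y)$ is bounded by a uniform constant on $\partial B(y,1)$ and tends to $0$ at infinity.
Since $G(\cdot,z)$ is positive and superharmonic, the minimum principle outside $B(y,1)$ gives
\[ G(x,z) \geq c' \min \{ G(x,y), 1 \} \min \{ G(y,z), 1 \} \]
for all $x$.
In other words,
\begin{equation} \label{eq:triangle}
u^+(x,z) \leq u^+(x,y) + u^+(y,z) + C_0.
\end{equation}
In particular $u^+ \leq C(1 + \dist)$.

The process $u^+(X_s,X_t) + C_0$ is therefore subadditive and integrable, also after taking the supremum over $0 \leq s \leq t \leq 1$.
It depends only on the projection of the path to $M$, which is stationary and ergodic if its starting point is uniformly distributed.
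By Kingman's theorem, $u^+(X_0,X_t)/t$ converges almost surely to a constant $\gamma \in [0,\infty)$.
The same holds for every starting point, by (\ref{eq:triangle}) and because $X_1$ has a density.
By transience, $u^+(x,X_t) = u(x,X_t)$ for large $t$.

\emph{Step 2: $\gamma > 0$.}
Let $f(x,y) = |\nabla_x u(x,y)|$.
By (\ref{eq:flux}) and the coarea formula, $\int_{\{ 0 \leq u \leq L \}} f^2 G \, dx = L$ for each $y$.
We integrate over $y \in D$ and apply (\ref{eq:swap}) and (\ref{eq:occupation}) to get
\[ \int_D \IE_x \Big[ \frac1L \int_0^\infty \mathbf{1}_{\{ 0 \leq u(x,X_t) \leq L \}} \, f(x,X_t)^2 \, dt \Big] dx = \vol(M). \]
Almost surely $f(x,X_t) \to |\nabla \log k_\xi|(x)$.
Suppose that $\gamma = 0$ and fix $N$.
Then almost every path has a time $t_0$ such that, for large $L$, the indicator function equals $1$ on $[t_0, NL]$.
Fatou's lemma and (\ref{eq:kaimanovich}) give $N \beta \leq 1$.
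As $N$ is arbitrary, this contradicts $\beta > 0$.

\emph{Step 3: the moment bound.}
Put $A = 4/\gamma$.
We claim that
\begin{equation} \label{eq:uniformtail}
\sup_{z \in \td M} \IP_z \big( u(z,X_t) \leq 3L \ \text{for some} \ t \geq AL \big) \longrightarrow 0 \qquad \text{as} \quad L \to \infty.
\end{equation}
It suffices to consider $z \in D$.
For such $z$ we have $p_1(z,\cdot) \leq C p_2(o,\cdot)$ and $|u^+(z,\cdot) - u^+(o,\cdot)| \leq C$.
By the Markov property, the probability in (\ref{eq:uniformtail}) is therefore at most
\[ C\, \IP_o \big( u^+(o,X_t) \leq 3L + C \ \text{for some} \ t \geq AL \big) \]
once $AL \geq 1$.
This tends to $0$ by Step 1, which proves the claim.

Now let $L \geq C_0$ be so large that the supremum in (\ref{eq:uniformtail}) is at most $\frac12$.
Consider the closed set $B = \{ u(x,\cdot) \leq L \}$.
If $z \in B$, then $B \subset \{ u(z,\cdot) \leq 3L \}$ by (\ref{eq:triangle}).
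So a path starting anywhere in $B$ spends more than time $AL$ in $B$ with probability at most $\frac12$.
Apply the strong Markov property at the moments when the time spent in $B$ reaches a multiple of $AL$.
This gives $\IP_x (T_L > jAL) \leq 2^{-j}$ for all $j$ and $x$, and hence the moment bound for large $L$.
The remaining values of $L$ are covered because $T_L$ is monotone in $L$.
\end{proof}

\section{Proof of the Key Lemmas} \label{sec:key}
In this section $M$ is a closed aspherical $3$-manifold, so $\td M$ is contractible.

\subsection{The level sets of the Green's function}
\begin{proof}[Proof of the Key Lemma]
\emph{Step 1: each regular level set $\Sigma_s = \{ G = s \}$ is connected.}
As $\td M$ is contractible, each component of $\Sigma_s$ bounds a compact domain.
This domain contains the pole, since otherwise $G$ would be constant on it.
Two such domains intersect and have disjoint connected boundaries, and $\td M$ is not compact, so they are nested.
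But then $G$ is constant on the region between their boundaries, which is impossible.
It follows that the Gauss curvature $K$ of $\Sigma_s$ satisfies
\begin{equation} \label{eq:GB}
\int_{\Sigma_s} 2K = 4\pi \chi(\Sigma_s) \leq 8\pi.
\end{equation}

\emph{Step 2: a pointwise inequality.}
Let $w = |\nabla G| = fG$, and work on the set $\{ w > 0 \}$ away from the pole.
Let $\mathbf{n} = \nabla G / w$, and let $A$ and $H$ be the second fundamental form and the mean curvature of the level sets.
Since $G$ is harmonic, $wH = -\partial_{\mathbf{n}} w$.
The Bochner formula, the decomposition of the Hessian and the Gauss equation read
\begin{align*}
w \Delta w + |\nabla w|^2 &= |\nabla^2 G|^2 + w^2 \Ric(\mathbf{n},\mathbf{n}), \\
|\nabla^2 G|^2 &= w^2 |A|^2 + 2 |\nabla^\Sigma w|^2 + (\partial_{\mathbf{n}} w)^2, \\
2 \Ric(\mathbf{n},\mathbf{n}) &= R - 2K + H^2 - |A|^2.
\end{align*}
Together with $|A|^2 = |\mathring A|^2 + \frac12 H^2$ they give
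\[ w \Delta w = |\nabla^\Sigma w|^2 + \tfrac34 (\partial_{\mathbf{n}} w)^2 + \tfrac12 w^2 \big( R - 2K + |\mathring A|^2 \big). \]
The first two terms on the right add up to at least $\frac34 |\nabla w|^2$.
From $\nabla w = G \nabla f + f \nabla G$ we obtain $|\nabla w|^2 \geq 2 w \langle \nabla f, \nabla G \rangle + f^2 w^2$.
Therefore
\begin{equation} \label{eq:pointwise}
2 \Delta w - 3 \langle \nabla f, \nabla G \rangle \geq w \big( \tfrac32 f^2 + R + |\mathring A|^2 - 2K \big) = Q(G)\, G - 2 K w.
\end{equation}

\emph{Step 3: integration by parts.}
The function $\eta = \varphi(u/L)$ has compact support in $\{ 0 \leq u \leq L \}$, and $|\nabla \eta| \leq C/L$ by (\ref{eq:interior}).
Let $\zeta$ be a smooth non-decreasing function with $\zeta = 0$ on $(-\infty,1]$ and $\zeta = 1$ on $[2,\infty)$.
For $\kappa > 0$ we have
\begin{align*}
\int \eta\, \zeta(w/\kappa)\, \Delta w &= - \int \zeta(w/\kappa) \langle \nabla \eta, \nabla w \rangle - \frac1\kappa \int \eta\, \zeta'(w/\kappa) |\nabla w|^2 \\
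&\leq \int |\nabla \eta|\, |\nabla^2 G|.
\end{align*}
The Bochner formula and Kato's inequality show that $\Delta w \geq -Cw$ on $\{ w > 0 \}$.
So we may let $\kappa \to 0$ by monotone convergence.

The vector field $f \nabla G$ is Lipschitz on the support of $\eta$, and its divergence is $\langle \nabla f, \nabla G \rangle$ almost everywhere.
Hence $\int \eta \langle \nabla f, \nabla G \rangle = - \int f \langle \nabla \eta, \nabla G \rangle$.
Using (\ref{eq:interior}) again, we conclude that
\begin{equation} \label{eq:byparts}
\int_{\{ w > 0 \}} \eta \big( 2 \Delta w - 3 \langle \nabla f, \nabla G \rangle \big) \leq \frac{C}{L} \int_{\{ 0 \leq u \leq L \}} G.
\end{equation}

\emph{Step 4: conclusion.}
The integrand on the left of (\ref{eq:byparts}) is bounded from below, and so is $\eta Q(G) G$.
We may thus apply the coarea formula to both.
By Sard's theorem almost every level is regular, and on regular levels we use (\ref{eq:pointwise}) and (\ref{eq:GB}).
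As $\eta$ is constant on each level set and vanishes for $G \geq 1$, the left side of (\ref{eq:byparts}) is at least
\[ \int_{\td M} \eta\, Q(G)\, G - 8\pi \int_0^1 \varphi \Big( \frac{-\log s}{L} \Big) ds. \]
The last integral is at most $\max \varphi$, and the lemma follows.
\end{proof}

\subsection{Sending the pole to infinity}
We note three properties of the quantity $Q(k)(x)$ defined in (\ref{eq:defQ}).
It does not change if $k$ is multiplied by a constant.
It is bounded from below by a constant $-C$ that does not depend on $k$ or $x$.
Finally, it is lower semicontinuous under smooth convergence of $k$.
Indeed, it is continuous where $f > 0$, and near $f = 0$ we have $Q \geq -Cf$.

\begin{proof}[Proof of the Key Lemma at infinity]
Fix $\varphi$ as in the Key Lemma with $\int \varphi = 1$.
By the symmetry of $G$, (\ref{eq:occupation}) and Lemma \ref{Lem:occupation},
\[ \int_{\{ 0 \leq u(\cdot,y) \leq L \}} G(x,y)\, dx \leq \IE_y T_L \leq CL. \]
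So the right side of the inequality in the Key Lemma is bounded independently of $y$ and $L$.
We integrate that inequality over $y \in D$, exchange the variables by (\ref{eq:swap}), and apply (\ref{eq:occupation}).
After division by $L$ this gives
\begin{equation} \label{eq:YL}
\int_D \IE_x [ Y_L ] \, dx \leq \frac{C}{L},
\end{equation}
where
\[ Y_L = \frac1L \int_0^\infty \varphi \Big( \frac{u(x,X_t)}{L} \Big)\, Q \big( G(\cdot,X_t) \big)(x) \, dt. \]

Consider a path for which $u(x,X_t)/t \to \gamma$ and $G(\cdot,X_t)/G(o,X_t) \to k_\xi$.
Substitute $t = L\tau$.
The factor $\varphi(u(x,X_{L\tau})/L)$ converges to $\varphi(\gamma \tau)$.
For large $L$ it is supported in a fixed compact interval of positive values of $\tau$.
By the lower bound and the semicontinuity of $Q$,
\[ \liminf_{L \to \infty} Y_L \geq Q(k_\xi)(x) \int_0^\infty \varphi(\gamma\tau)\, d\tau = \gamma^{-1} Q(k_\xi)(x). \]
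Moreover $Y_L \geq -C T_L / L$, and the variables $T_L/L$ are uniformly integrable by Lemma \ref{Lem:occupation}.
Hence Fatou's lemma applies to (\ref{eq:YL}), and it yields
\[ \gamma^{-1} \int_D \int Q(k_\xi)(x)\, d\nu_x(\xi)\, dx \leq 0. \qedhere \]
\end{proof}

\section{Proof of the main results} \label{sec:main}
Write $V = \vol(M,g)$, and let $\mu$ be the measure $d\nu_x(\xi)\,dx$ on pairs $(x,\xi)$ with $x \in D$.
It has total mass $V$.
From now on $f = |\nabla \log k_\xi|(x)$, which is bounded by the gradient estimate for positive harmonic functions.
Formula (\ref{eq:kaimanovich}) and the Key Lemma at infinity state that
\begin{equation} \label{eq:master}
\int f^2 \, d\mu = \beta V \qquad \text{and} \qquad \int f \big( f^2 + \tfrac23 R + \tfrac23 |\mathring A|^2 \big) \, d\mu \leq 0.
\end{equation}

\subsection{The entropy bound}
\begin{proof}[Proof of Theorem \ref{Thm:entropy}]
We may assume that $\beta > 0$.
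By (\ref{eq:master}) and H\"older's inequality,
\[ \int f^3 d\mu \leq \int \tfrac23 R_- f \, d\mu \leq \Big( \int_M \big( \tfrac23 R_- \big)^{3/2} \Big)^{2/3} \Big( \int f^3 d\mu \Big)^{1/3}. \]
So $\int f^3 d\mu \leq \int_M (\frac23 R_-)^{3/2}$.
Jensen's inequality gives $\beta^{3/2} V \leq \int f^3 d\mu$, and (\ref{eq:integralbound}) follows.

Now let $R \geq -6$.
Inserting the identity $f^3 - 4f = 2(f^2-4) + (f-2)^2(f+2)$ into (\ref{eq:master}), we find
\[ 2(\beta - 4) V + \int \Big( (f-2)^2(f+2) + \tfrac23 f \big( R + 6 + |\mathring A|^2 \big) \Big) d\mu \leq 0. \]
Hence $\beta \leq 4$.

Suppose that $\beta = 4$.
Then $f = 2$, $R = -6$ and $\mathring A = 0$ hold $\mu$-almost everywhere.
The measures $\nu_x$ are mutually equivalent and equivariant.
So for some $\xi$ these identities hold almost everywhere on $\td M$, and by continuity everywhere.
The function $r = -\frac12 \log k_\xi$ then satisfies $|\nabla r| = 1$ and $\Delta r = 2$, and its level sets are umbilic.
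Thus $\nabla^2 r = g - dr^2$, and the metric is a warped product $dr^2 + e^{2r} g_\Sigma$.
Its scalar curvature is $-6 + 2e^{-2r} K_{g_\Sigma}$, so $g_\Sigma$ is flat and $g$ is hyperbolic.
Conversely, $\beta = 4$ in $\IH^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:drift}]
The first assertion follows from $\ell^2 \leq \beta$ and Theorem \ref{Thm:entropy}.
For the second, insert the maximum principle bound $R \geq -\frac{3}{2t}$ into (\ref{eq:integralbound}).
\end{proof}

\subsection{Stability of the volume inequality}
In this subsection all constants are universal.

\begin{proof}[Proof of Theorem \ref{Thm:stability}]
Put $V_0 = \vol(M,g_0)$ and identify $(\td M, g_0)$ with $\IH^3$.
Since $\Gamma$ is not amenable, $\lambda_0 > 0$ by \cite{Bro}, and so $\beta > 0$.

\emph{Step 1: the map.}
The manifold $(\td M, g)$ is Gromov hyperbolic and has bounded geometry and $\lambda_0 > 0$.
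By Ancona's theorem \cite{Anc}, its Martin boundary is equivariantly identified with its Gromov boundary $\partial \IH^3$.

The measures $\nu_x$ have no atoms.
Indeed, $\max_\xi \nu_x(\{\xi\})$ is a $\Gamma$-invariant subharmonic function of $x$, and so it is constant.
If it were positive, then by the strong maximum principle the set of heaviest atoms would not depend on $x$.
This set would be finite and $\Gamma$-invariant, which is impossible.

Let $B_\xi$ be the Busemann functions of $\IH^3$, so that $\nabla^2 B_\xi = g_0 - dB_\xi^2$.
As in \cite{BCG}, the function $\int B_\xi \, d\nu_x(\xi)$ is proper and strictly convex.
Let $\Phi(x)$ be its minimum point.
It is determined by
\begin{equation} \label{eq:barycenter}
\int \nabla B_\xi(\Phi(x)) \, k_\xi(x) \, d\nu_o(\xi) = 0.
\end{equation}
The map $\Phi$ is equivariant, and it is smooth by the implicit function theorem.
It descends to a map of $M$ that is homotopic to the identity, so $\int_M \Jac \Phi = V_0$.

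\emph{Step 2: its differential.}
Fix $x$ and choose oriented orthonormal bases at $x$ and $\Phi(x)$.
Put $e = e(x) = \frac14 \int f^2 d\nu_x$.
If $e = 0$, then $d\Phi = 0$ at $x$.
Otherwise define
\[ P = 3 \int \nabla B_\xi \otimes \nabla B_\xi \, d\nu_x, \qquad S = \frac{3}{4e} \int \nabla \log k_\xi \otimes \nabla \log k_\xi \, d\nu_x. \]
These are non-negative symmetric matrices of trace $3$.
The matrix $3 - P$ is positive definite because $\nu_x$ has no atoms.
Differentiating (\ref{eq:barycenter}) gives
\[ \big( 1 - \tfrac13 P \big) d\Phi = - \int \nabla B_\xi \otimes \nabla \log k_\xi \, d\nu_x. \]
By the Cauchy--Schwarz inequality, the right side equals $(\frac13 P)^{1/2}\, O\, (\frac{4e}{3} S)^{1/2}$ for some matrix $O$ of operator norm at most $1$.
Thus
\begin{equation} \label{eq:dPhi}
d\Phi = e^{1/2} \cdot 2(3-P)^{-1} P^{1/2} \cdot O \cdot S^{1/2}.
\end{equation}

Let $\sigma_1 = 3$, $\sigma_2$ and $\sigma_3 \leq 1$ be the elementary symmetric functions of the eigenvalues of $P$.
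Newton's inequality $\sigma_2^2 \geq 3\sigma_1\sigma_3$ gives $\det(3-P) = 3\sigma_2 - \sigma_3 \geq 9 \sigma_3^{1/2} - \sigma_3$.
Hence $a := \det \big( 2(3-P)^{-1} P^{1/2} \big)$ satisfies
\begin{equation} \label{eq:abound}
0 \leq a \leq \frac{8}{9 - (\det P)^{1/2}} \leq 1.
\end{equation}
Also $|\det O| \leq 1$ and $\det S \leq 1$.
We conclude that
\begin{equation} \label{eq:Jac}
\Jac \Phi = e^{3/2} \cdot a \cdot \det O \cdot (\det S)^{1/2} \qquad \text{and} \qquad |\Jac \Phi| \leq e^{3/2}.
\end{equation}

\emph{Step 3: the integral estimates.}
Since $R \geq -6$, (\ref{eq:master}) implies $\int (f^3 - 4f)\, d\mu \leq 0$.
By the identity $3(f^3 - 4f) = 2(f^3 - 8) + (f-2)^2(f+4)$, this means that
\[ \frac18 \int f^3 d\mu + \frac1{16} \int (f-2)^2 (f+4) \, d\mu \leq V. \]
On the other hand, (\ref{eq:Jac}) and Jensen's inequality give
\[ V_0 \leq \int_M e^{3/2} \leq \frac18 \int f^3 d\mu. \]
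It follows that $\mathcal{D} = V - V_0 \geq 0$, that $\int_M e^{3/2} \leq V$, and that $\int (f-2)^2 d\mu \leq 4\mathcal{D}$.
The triangle inequality in $L^2(\nu_x)$ gives $(e^{1/2}-1)^2 \leq \frac14 \int (f-2)^2 d\nu_x$.
So the non-negative function
\[ \rho = (e^{1/2} - 1)^2 + \big( e^{3/2} - \Jac \Phi \big) \]
satisfies $\int_M \rho \leq 2 \mathcal{D}$.

\emph{Step 4: conclusion.}
Consider a point at which $\rho$ is below a small universal constant.
There $e$ is close to $1$.
By (\ref{eq:Jac}), each of $a$, $\det O$ and $\det S$ is at least $1 - C\rho$.
By (\ref{eq:abound}), so is $\det P$.
On non-negative symmetric matrices of trace $3$, the determinant attains its maximum only at the identity, and this maximum is non-degenerate.
The singular values of $O$ lie between $\det O$ and $1$.
Hence
\[ |P-1|^2 + |S-1|^2 + \dist(O,\SO(3)) \leq C\rho, \]
and (\ref{eq:dPhi}) yields $\dist(d\Phi,\SO(3))^2 \leq C\rho$.
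Consequently $\min \{ 1, \dist(d\Phi,\SO(3))^2 \} \leq C\rho$ at every point of $M$.
This proves (\ref{eq:stability}).

For the last assertion, note that $\dist(d\Phi,\SO(3)) \leq \delta$ outside a set of volume $C\delta^{-2}\mathcal{D}$.
Off this set $\Jac \Phi \geq \frac18$.
Let $N(z) \geq 1$ be the number of preimages of $z \in M$.
By the area formula, $\int_M N \, d\!\vol_{g_0} = \int_M |\Jac \Phi| \leq V$, so
\[ \int_{\{ N \geq 2 \}} N \, d\!\vol_{g_0} \leq 2 \int_M (N-1) \, d\!\vol_{g_0} \leq 2\mathcal{D}. \]
Therefore the points with $\Jac \Phi \geq \frac18$ that are mapped into $\{ N \geq 2 \}$ have total volume at most $16 \mathcal{D}$.
After removing them as well, $\Phi$ is injective.
\end{proof}

\section{Higher dimensions} \label{sec:higher}
We begin with a lower bound for the entropy.

\begin{Lemma} \label{Lem:lower}
Let $(M,g)$ be closed.
Suppose that $W \subset M$ is isometric to a product $N \times [0,L]$ with $N$ closed and connected.
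Let $\widehat N$ be the covering of $N$ that belongs to the kernel of $\pi_1(N) \to \pi_1(M)$.
Then
\[ \beta \geq 4 \lambda_0(\widehat N) \, \frac{\vol(W)}{\vol(M)}. \]
\end{Lemma}

\begin{proof}
The preimage $\td W \subset \td M$ is a union of copies of $\widehat N \times [0,L]$.
Applying the definition of $\lambda_0$ to $\sqrt{p_t(x,\cdot)}$ on each slice, we get
\[ - \frac{d}{dt} \int_{\td M} p_t \log p_t \, dy = 4 \int_{\td M} \big| \nabla_y \sqrt{p_t} \big|^2 dy \geq 4 \lambda_0(\widehat N) \int_{\td W} p_t(x,y)\, dy. \]
The average of the last integral over $x$ in a fundamental domain is $\vol(W)/\vol(M)$.
Integrating in $t$ proves the lemma.
\end{proof}

We use the Gromov--Lawson construction \cite{GL} in two forms.
First, a regular neighborhood of a complex of codimension at least $3$ in $\IR^n$ carries a metric of positive scalar curvature that is a product near the boundary (\cite{Gaj}, \cite{Car}).
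Second, a surgery of codimension at least $3$ can be performed by changing the metric only near the surgery sphere, while lowering the minimum of $R$ by an arbitrarily small amount (see \cite{BD}).

\begin{proof}[Proof of Theorem \ref{Thm:higher}]
Let $\gamma_1, \gamma_2 \in \pi_1(M)$ generate a free group of rank $2$, and choose a metric on $M$ with $R > -1$.
Let $U \subset \IR^n$ be a regular neighborhood of a wedge of two circles, and let $N = \partial U$.
Since $n \geq 4$, the double
\[ X = U \cup_N U' \cong (S^1 \times S^{n-1}) \# (S^1 \times S^{n-1}) \]
has a metric of positive scalar curvature that is a product near $N$.
The induced metric $g_N$ then has positive scalar curvature too.
The groups $\pi_1(N) \cong \pi_1(U') \cong \pi_1(X)$ are free on two generators $a_1, a_2$, which run along the two handles.

Form $M \# X$ at a point of $U'$ away from $N$.
In $M \# U'$ choose disjoint embedded circles $c_1, c_2$, away from $N$, such that $c_i$ represents $a_i \gamma_i^{-1}$.
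We can arrange that $c_i$ crosses the non-separating sphere of the $i$-th summand of $X$ exactly once and misses that of the other.
Surgery on these circles cancels both summands.
So the result is diffeomorphic to $M$, and in it $a_i$ represents $\gamma_i$.
All surgeries have codimension at least $3$.
We obtain a metric on $M$ with $R > -1$ that contains a product collar over $(N,g_N)$, and the image of $\pi_1(N)$ in $\pi_1(M)$ is free of rank $2$.
By Brooks' theorem \cite{Bro}, the number $\lambda = \lambda_0(\widehat N, g_N)$ is positive.

Fix $\varepsilon \in (0,1)$.
Cut $M$ along $N$ and insert a warped product $ds^2 + b(s)^2 g_N$.
Here $b$ decreases from $1$ to $\varepsilon$, equals $\varepsilon$ on an interval of length $L$, and then returns to $1$.
The scalar curvature of this piece is
\[ b^{-2} R_{g_N} - 2(n-1) \frac{b''}{b} - (n-1)(n-2) \frac{(b')^2}{b^2}. \]
It is positive if the two transitions are slow enough, and they can be chosen independently of $L$.
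As $L \to \infty$, the middle part takes up a fraction of the volume that tends to $1$.
By Lemma \ref{Lem:lower}, $\beta \geq 2 \varepsilon^{-2} \lambda$ for large $L$.
Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
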